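\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{thmA}{Theorem \ref{thm:existence}}
\newtheorem*{thmB}{Theorem \ref{thm:classification}}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\gldim}{gldim}
\DeclareMathOperator{\Ku}{Ku}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cone}{Cone}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cU}{\mathcal U}
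\newcommand{\cV}{\mathcal V}\newcommand{\cX}{\mathcal X}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\eps}{\varepsilon}
\newcommand{\tC}{\widetilde C}\newcommand{\tD}{\widetilde{\mathcal D}}
\newcommand{\pt}{\mathrm{pt}}

\begin{document}
\title{Stability conditions and fake cubic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct indecomposable non-commutative smooth projective varieties of global dimension $\frac53$ which have the Euler form of the Kuznetsov component of a cubic threefold, but do not come from cubic threefolds. They arise from orders of degree $3$ on the plane, ramified along a quartic. Conversely, we prove that a category with this Euler form comes from a cubic threefold or from such an order, provided that it has a stability condition of global dimension less than $2$ with proper moduli spaces, and a stable object with two-dimensional $\mathrm{Ext}^1$.
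\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Stability conditions were introduced by Bridgeland \cite{Bri} as a mathematical form of the $\Pi$-stability of D-branes. They are mostly used to produce moduli spaces in a category which is already understood. One can also reverse the logic, and ask which categories can carry a stability condition of a given kind.

The global dimension $\gldim(\sigma)$ of \cite{Qiu} organizes this question. It is the supremum of the phase differences across nonzero morphisms between semistable objects. Below $1$ there are only Dynkin quivers \cite{KOT}. Sung \cite{Sung} began the classification in the range $\gldim(\sigma)<2$, where all moduli spaces of stable objects are smooth. He proved that below $\frac65$, a connected category without exceptional objects is the derived category of a curve.

The basic objects in such a classification are the categories with no semi-orthogonal decomposition. Apart from points and curves, the only candidate below $2$ that we know of in the literature is the Kuznetsov component $\Ku(Y)$ of a smooth cubic threefold $Y$. Its Serre functor satisfies $S^3\cong[5]$ \cite{Kuz}, and it has a stability condition of global dimension $\frac53$ \cite{BMMS,BLMS,PY}. Is there anything else?

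In this article we show that there is a further family, which neither the Euler form nor the global dimension distinguishes from cubic threefolds. We then use moduli spaces to prove that, under the assumptions below, there is no third family with this Euler form.

\subsection{Summary of results}
We work over $\C$. A \emph{geometric non-commutative scheme} is an admissible subcategory of the derived category of a smooth projective variety \cite{Orl16}. Our first result is the existence of \emph{fake cubics}.

\begin{thmA}
There exists a geometric non-commutative scheme $\cD$ with the following properties.
\begin{enumerate}
\item $\cD$ has no exceptional objects and no non-trivial semi-orthogonal decompositions.
\item $K_{num}(\cD)$ with its Euler form is isometric to $K_{num}(\Ku(Y))$.
\item $\inf_\sigma\gldim(\sigma)=\frac53$, attained by a Serre-invariant stability condition.
\item $S^6\cong[10]$, but $S^3\not\cong[5]$.
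\end{enumerate}
In particular, $\cD$ is neither the derived category of a variety nor the Kuznetsov component of a cubic threefold.
\end{thmA}

The construction is explicit. From the Clifford algebra of a binary cubic form we obtain a sheaf of algebras $\cA$ of rank $9$ on $\PP^2$, ramified along a smooth quartic, with $R\Gamma(\cA)=\C$. The category is $\Ku(\cA)=\cA^\perp\subset D^b(\PP^2,\cA)$. We call such an $\cA$ an \emph{exceptional order of type $(4,3)$}; see Definition~\ref{def:order}.

A \emph{numerical cubic} is a geometric non-commutative scheme with the Euler form of $\Ku(Y)$, a stability condition of global dimension less than $2$ with proper moduli, and a stable object $E$ with $\hom^1(E,E)=2$; see Definition~\ref{def:cubic}. We call such objects \emph{lines}. The lines of a given class and phase form a surface $M$.

\begin{thmB}
A category $\cD$ is a numerical cubic if and only if one of the following holds.
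\begin{enumerate}
\item $\cD\simeq\Ku(Y)$ for a smooth cubic threefold $Y$. In this case $S^3\cong[5]$, and $M$ has $(K^2,p_g,q)=(45,10,5)$.
\item $\cD\simeq\Ku(\cA)$ for an exceptional order of type $(4,3)$. In this case $S^3\not\cong[5]$, and $M$ has $(K^2,p_g,q)=(16,5,4)$.
\end{enumerate}
\end{thmB}

In the first case $M$ is the Fano surface of $Y$ \cite{PY}. In the second it has the invariants of Schoen's surfaces \cite{Sch07}, and its Albanese variety is isogenous to an abelian fourfold of Weil type. These fourfolds vary in four moduli (Corollary~\ref{cor:moduli}).

We do not classify all indecomposable categories of global dimension less than $2$. It would be interesting to know whether points, curves, cubic threefolds and fake cubics exhaust them.

\subsection{Related works}
The description of $\Ku(Y)$ by a quaternion order ramified along a quintic is due to \cite{BMMS}. Orders of degree $3$ ramified along a quartic appear in Chan and Kulkarni's classification of del Pezzo orders \cite{CK}. The centre of the Clifford algebra of a binary cubic was found by Haile \cite{Hai}, see also \cite{WW}; we rederive the relation that we need.

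Our construction of the stability condition adapts \cite{BMMS,BLMS,PY}. Lemma~\ref{lem:gepner} follows the uniqueness argument of \cite{FP}, and Lemma~\ref{lem:cone} is a case of the extension lemma of \cite{LLPZ}. Section~\ref{sec:lines} rests on the method of Mukai and Beauville of expressing the diagonal of a moduli space through the universal family \cite{Bea95}. The plan of reconstructing a category from a moduli space of point-like objects is the one followed in \cite{Sung}. A numerical cubic has no such objects, so we first enlarge it. The search for a second family was suggested by an analogy with the list of rank one $\mathcal N=2$ superconformal theories in \cite{ALLM}, on which no proof depends.

\subsection{Organization}
In Section~\ref{sec:stable} we prove the formal properties of numerical cubics. In Section~\ref{sec:orders} we show that exceptional orders give numerical cubics, and in Section~\ref{sec:clifford} we construct orders of type $(4,3)$. These three sections suffice for Theorem~\ref{thm:existence}. In Section~\ref{sec:lines} we compute the invariants of the surface of lines, and in Section~\ref{sec:reconstruction} we reconstruct an order from a general line. The main theorems are deduced in Section~\ref{sec:main}.

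\section{Stable objects on numerical cubics}\label{sec:stable}
We write $Z$ for the central charge and $\cP$ for the slicing of a stability condition. Let $\zeta=e^{\pi i/3}$, and equip $\Z[\zeta]$ with the form
\begin{equation}\label{eq:euler}
\chi(r+d\zeta,\,r'+d'\zeta)=-(rr'+dr'+dd').
\end{equation}
This is the Euler form of a cubic threefold \cite{BMMS}. It is invariant under rotations and satisfies $\chi(x,x)=-|x|^2$. Moreover,
\[
\chi(1,\zeta^k)=-1,\,0,\,1,\,1,\,0,\,-1\qquad\text{for }k=0,\dots,5 .
\]

\begin{defn}\label{def:cubic}
A geometric non-commutative scheme $\cD$ is a \emph{numerical cubic} if $K_{num}(\cD)\cong(\Z[\zeta],\chi)$ and there is a numerical stability condition $\sigma$ such that:
\begin{enumerate}
\item $\gldim(\sigma)<2$;
\item there is a \emph{line}, that is, a stable object $E$ with $\hom^1(E,E)=2$;
\item $\sigma$ has \emph{proper moduli}: the semistable objects of each class and phase form an open substack of finite type in the stack of objects of $\cD$, with a proper good moduli space.
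\end{enumerate}
\end{defn}

Condition (3) is not used until Section~\ref{sec:lines}. Put $\rho=S^{-1}[2]$, so that Serre duality reads
\begin{equation}\label{eq:serre}
\Hom^i(F,F')=\Hom^{2-i}(F',\rho^{-1}F)^* .
\end{equation}
Since $\chi(x,y)=\chi(\zeta y,x)$, the functor $\rho$ acts on $K_{num}(\cD)$ as multiplication by $\zeta$. The goal of this section is the following.

\begin{prop}\label{prop:formal}
A numerical cubic has no exceptional objects and no non-trivial semi-orthogonal decompositions. It satisfies $\inf_\sigma\gldim(\sigma)=\frac53$, and the infimum is attained by a Serre-invariant stability condition.
\end{prop}

\begin{lemma}\label{lem:gepner}
After acting on $\sigma$ by $\widetilde{GL}{}_2^+(\mathbb R)$, we have $Z(x)=x$ and $\rho\cP(\varphi)=\cP(\varphi+\frac13)$.
\end{lemma}
\begin{proof}
A semistable object has self-extensions only in degrees $0$ and $1$, so it has $\hom^1\geq2$. By the weak Mukai lemma \cite[Lemma 2.4]{Sung}, $\hom^1(F,F)$ is at least the sum of the corresponding numbers for the Harder--Narasimhan factors of $F$. Thus $\hom^1(F,F)\geq2$ for all $F\neq0$, and by \cite[Lemma 2.5(2)]{Sung} equality implies that $F$ is stable.

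Let $E$ be a line. Its class is a unit, which we may take to be $1$. All $\rho^kE$ are stable, and $\Hom^i(\rho^{k+1}E,\rho^kE)\neq0$ for $i=1,2$ by \eqref{eq:serre}. Hence consecutive phases differ by a number in $(0,1)$. We may therefore normalize so that $Z(x)=x$ and $\rho^kE\in\cP(\frac k3)$. It remains true that morphisms raising the phase by $2$ or more vanish, which is all that the weak Mukai lemma uses.

Define $\sigma'$ by $\cP'(\varphi)=\rho\cP(\varphi-\frac13)$. It has the same central charge, and $\rho^kE\in\cP'(\frac k3)$. Suppose $0\neq F\in\cP(\varphi)\cap\cP'(\varphi')$, so that $\varphi\equiv\varphi'$ modulo $2$. Choose $k$ with $\varphi-\frac k3\in(\frac13,\frac23]$. Then $\chi(\rho^kE,F)>0$, so $\Hom(\rho^kE,F)\neq0$ and $\varphi'>\varphi-2$. By symmetry, $\varphi=\varphi'$.

We now show by induction on $\hom^1(F,F)$ that $F$ is $\sigma$-semistable if and only if it is $\sigma'$-semistable. If $F$ is unstable for one of them, then its factors have smaller $\hom^1$. They are therefore semistable of the same phases for the other, and so $F$ is unstable for both.
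\end{proof}

We always use this normalization. The functor $S$ then raises phases by $\frac53$, so $\gldim(\sigma)=\frac53$. The lines are the semistable objects whose class is a unit.

\begin{lemma}\label{lem:cone}
Let $E,F$ be lines of phases $\varphi,\varphi+\frac13$. The cone $G$ of a nonzero morphism $E\to F$ is a line of phase $\varphi+\frac23$.
\end{lemma}
\begin{proof}
We have $G\in\cP[\varphi+\frac13,\varphi+1]$, and the lattice points in this sector are freely generated by $[F]$ and $[E[1]]$. If $G$ is unstable, it therefore has two factors, and the first is a line $E'[1]$ of the same class and phase as $E[1]$. Since $\Hom(E'[1],F)=0$, the composition $E'[1]\to G\to E[1]$ is nonzero, hence an isomorphism. The triangle splits, a contradiction.
\end{proof}

\begin{lemma}\label{lem:sod}
Let $\cD=\langle\cD_1,\cD_2\rangle$, let $E$ be stable, and let $B\to E\to A$ be its decomposition with $A\in\cD_1$ and $B\in\cD_2$. If $A$ and $B$ are nonzero, then their classes are nonzero and $|Z(E)|^2\geq3$.
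\end{lemma}
\begin{proof}
Let $\varphi$ be the phase of $E$. Take cohomology in the heart $\cH=\cP[\varphi,\varphi+1)$, in which $E$ is simple. Between objects of $\cH$ only $\Hom^0,\Hom^1,\Hom^2$ can be nonzero. Hence the column $p=1$ survives in the spectral sequence
\[
E_2^{p,q}=\bigoplus_i\Hom^p(H^iB,H^{i+q}A)\Rightarrow\Hom^{p+q}(B,A)=0 .
\]
So $\Hom^1(H^iB,H^jA)=0$ for all $i,j$. On the other hand, every nonzero $X\in\cH$ has $\chi(X,X)<0$, and thus $\Hom^1(X,X)\neq0$.

For $j\neq-1,0$ we have $H^jA\cong H^{j+1}B$, so these objects vanish. What remains is
\[
0\to H^{-1}A\to H^0B\to E\to H^0A\to H^1B\to0 .
\]
Put $X=H^{-1}A$, and let $I$ be the image of $H^0B$ in $E$. Then $I$ is $0$ or $E$, so $\Hom^2(I,X)=0$. Together with $\Hom^1(H^0B,X)=0$, this gives $\Hom^1(X,X)=0$, and $X=0$.

If $I=E$, then $H^0A\cong H^1B$ vanishes and $A=0$. So $I=0$, and $0\to E\to A\to B[1]\to0$ is exact in $\cH$. The angle from $Z(B)$ to $Z(A)$ lies in $(0,\pi]$, and $\chi(B,A)=0$ forces it to be $\frac\pi3$. Thus $|Z(A)+Z(B)|^2\geq3$.
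\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:formal}]
There are no exceptional objects since $\chi(x,x)\leq0$. By Lemma~\ref{lem:gepner} the upper Serre dimension is $\frac53$, and it bounds every $\gldim(\sigma)$ from below \cite[Proposition 3.9, Theorem 4.2]{KOT}.

Let $\cD=\langle\cD_1,\cD_2\rangle$ and let $E$ be a line. By Lemma~\ref{lem:sod}, each of $E,\rho E,\rho^2E$ lies in a component, so two of them lie in the same component $\cD_i$. Their classes span $K_{num}(\cD)$. By semi-orthogonality, every object of the other component has class zero. Lemma~\ref{lem:sod} now puts every stable object in $\cD_i$, so $\cD_i=\cD$.
\end{proof}

\section{Stability conditions from orders on the plane}\label{sec:orders}
\begin{defn}\label{def:order}
Let $(n,e)$ be $(5,2)$ or $(4,3)$. An \emph{exceptional order of type $(n,e)$} is a sheaf of algebras $\cA$ on $\PP^2$, locally free of rank $e^2$, such that:
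\begin{enumerate}
\item $\cA$ is Azumaya away from a smooth curve $C$ of degree $n$;
\item there is an invertible ideal $J$ with $J^e=\cA(-C)$ and $\cA^\vee\cong J^{1-e}$ as bimodules;
\item $\cA/J=\cO_{\tC}$ for a connected \'etale cover $\tC\to C$ of degree $e$, and the bimodule $J/J^2$ is twisted by a deck transformation $\gamma$ of order $e$;
\item $R\Gamma(\cA)=\C$.
\end{enumerate}
\end{defn}

Conditions (1)--(3) describe a maximal order with ramification $\tC\to C$. Condition (4) says that the right module $L=\cA$ is exceptional in $D^b(\cA)=D^b(\mathrm{Coh}\,\cA)$. We put $\Ku(\cA)=L^\perp$. In this section we prove the following.

\begin{prop}\label{prop:order}
The category $\Ku(\cA)$ is a numerical cubic. If $\cA$ has type $(4,3)$, then $S^3\not\cong[5]$.
\end{prop}

\subsection{The numerical Grothendieck group}
As $J$ is invertible and $\cA/J$ is regular of dimension one, $\cA$ locally has global dimension $2$, and reflexive modules are locally projective. Write $F\langle1\rangle=F\otimes_\cA\omega_\cA^{-1}$, where $\omega_\cA=\cA^\vee\otimes\cO(-3)$. The Serre functor of $D^b(\cA)$ is $\langle-1\rangle[2]$. Since $3e-n(e-1)=1$, we have
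\[
F\langle e\rangle=F\otimes\cO(1).
\]
The inverse Serre functor of $L^\perp$ is the ambient one followed by projection. So on $\Ku(\cA)$,
\begin{equation}\label{eq:rho}
\rho F=\Cone\big(\RHom(L,F\langle1\rangle)\otimes L\to F\langle1\rangle\big).
\end{equation}

\begin{lemma}\label{lem:geometric}
$\Ku(\cA)$ is a geometric non-commutative scheme.
\end{lemma}
\begin{proof}
On a chart $s^e=f$ of the $e$-th root stack of $(\PP^2,C)$, consider the algebra $\bigoplus_{i=0}^{e-1}s^{-i}J^i$. Modulo $s$ it is a crossed product for the Galois cover $\tC\to C$, so it is Azumaya. It is strongly $\Z/e$-graded, so its graded modules are the $\cA$-modules. Hence $D^b(\cA)$ is a direct factor of the derived category of a $\mu_e$-gerbe over the root stack. The derived category of a smooth proper Deligne--Mumford stack is geometric by \cite{BLS}.
\end{proof}

\begin{lemma}\label{lem:lattice}
There are additive integer-valued functions $r,d,\chi$ on $D^b(\cA)$ such that $\chi(L,F\langle m\rangle)=r\binom{m+1}2+dm+\chi$, and
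\begin{equation}\label{eq:RR}
\chi(F,F')=r\chi'+r'\chi-(rr'+dr'+dd').
\end{equation}
The map $Z=r+d\zeta$ identifies $K_{num}(\Ku(\cA))$ with $(\Z[\zeta],\chi)$.
\end{lemma}
\begin{proof}
At every point of $\PP^2$, closed or not, $\cA$ has a unique simple module, except at closed points of $C$. There the simple modules are the $\cO_p$ with $p\in\tC$, and these are numerically equivalent because $\tC$ is connected. By d\'evissage, $K_{num}(\cA)_{\mathbb Q}$ is spanned by $K_0(\PP^2)\otimes\cA$. Its filtration by dimension of support thus has three graded pieces, each of rank one.

On each piece $\langle1\rangle$ acts by a positive scalar whose $e$-th power is $1$. So $\langle1\rangle$ is unipotent, and $\chi(L,F\langle m\rangle)$ is an integer-valued polynomial of degree at most $2$. This defines $r,d,\chi$, and $r$ is the rank over $\cO_{\PP^2}$ divided by $e^2$. For $F=L$ the polynomial is invariant under $m\mapsto-1-m$ by Serre duality, so it equals $1+\binom{m+1}2$. Formula \eqref{eq:RR} now holds on the spanning classes $L\langle i\rangle$, hence in general.

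On $\Ku(\cA)$ we have $\chi=0$, and \eqref{eq:rho} gives $Z(\rho F)=\zeta Z(F)$. Finally, $I_p=\ker(L\to\cO_p)$ lies in $\Ku(\cA)$ and has $Z(I_p)=1$.
\end{proof}

\subsection{The stability condition}
We use the slope $\mu=d/r$ on $\mathrm{Coh}\,\cA$, with $\mu=+\infty$ on torsion modules. It is an increasing affine function of the usual slope. The module $L\langle i\rangle$ has $r=1$, so it is stable of slope $i$.

Let $\cU^{>\beta}$ consist of the complexes in degrees $\leq0$ whose $H^0$ has all slopes $>\beta$. Let $\cV^{\leq\beta}$ consist of the complexes in degrees $\geq0$ whose $H^0$ has all slopes $\leq\beta$. These form a bounded t-structure, and so do $\cU^{\geq\beta}$ and $\cV^{<\beta}$.

\begin{lemma}\label{lem:stab}
There is a stability condition on $\Ku(\cA)$ with central charge $Z$ such that
\[
\cP(>-\tfrac13)=\cU^{>-1}\cap\Ku(\cA),\qquad\cP(\geq0)=\cU^{\geq0}\cap\Ku(\cA).
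\]
Its semistable objects of phase in $(-\frac13,0]$ are the Gieseker semistable modules with $\chi=0$ and slope in $(-1,0]$.
\end{lemma}
\begin{proof}
Let $(\cU,\cV)$ be one of these t-structures with $L\in\cU$ and $L\langle-1\rangle\in\cV$. Let $U\to F\to V$ be the truncation of $F\in\Ku(\cA)$. Then $\Hom^i(L,V)\cong\Hom^{i+1}(L,U)$. The left side vanishes for $i\leq0$, and by Serre duality the right side vanishes for $i\geq1$. So the t-structure restricts to $\Ku(\cA)$.

Let $\cH$ be the heart so obtained from $\cU^{>-1}$. On $\cH$ we have $\operatorname{Im}(\zeta Z)=\frac{\sqrt3}2(r+d)\geq0$. If equality holds for $F\neq0$, then $H^0(F)$ has finite length and $\zeta Z(F)=-r(H^{-1}F)$. This is negative, since no nonzero module of finite length lies in $\Ku(\cA)$. Thus $\zeta Z$ is a stability function on $\cH$.

The heart $\cH$ is noetherian. Indeed, along an increasing chain $K_i\subset F$ the integer $r+d$ stabilizes, and after passing to a quotient we may assume it is zero. Then $-r(K_i)\leq r(H^{-1}F)$, while $-r$ increases along strict inclusions. Harder--Narasimhan filtrations exist by \cite[Proposition 4.10]{MS}, and the support property holds since $Z$ embeds the lattice discretely. After rotating, we get a stability condition with charge $Z$ and $\cP(-\frac13,\frac23]=\cH$.

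For $\beta\in(-1,0]$, the t-structure $\cU^{\geq\beta}$ induces a torsion pair in $\cH$. We have $d-\beta r\geq0$ on the torsion class, and $d-\beta r<0$ on nonzero torsion-free objects. So this torsion pair cuts $\cH$ at the phase of $1+\beta\zeta$, and the semistable objects of that phase are the slope semistable modules of slope $\beta$ in $\Ku(\cA)$.

A slope semistable module $F$ of slope $\beta$ has $\Hom^2(L,F)=0$. If $F\in\Ku(\cA)$, its submodules of slope $\beta$ therefore have $\chi\leq0$, and $F$ is Gieseker semistable. Conversely, if $F$ is Gieseker semistable with $\chi=0$, then $\Hom(L,F)=0$, and so $F\in\Ku(\cA)$.
\end{proof}

\begin{lemma}\label{lem:rotation}
This stability condition satisfies $\rho\cP(\varphi)=\cP(\varphi+\frac13)$.
\end{lemma}
\begin{proof}
We first claim that
\begin{equation}\label{eq:squeeze}
\rho\cP(>-\tfrac13)\subset\cP(\geq0),\qquad\rho\cP(\leq-\tfrac13)\subset\cP(<1).
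\end{equation}
If $F\in\cU^{>-1}$, then $F\langle1\rangle\in\cU^{>0}$ and $\Hom^i(L,F\langle1\rangle)=0$ for $i\geq2$. So $\rho F\in\cU^{\geq0}$ by \eqref{eq:rho}.

If $F\in\cV^{\leq-1}$, then $\rho F$ lies in degrees $\geq-1$. Its $H^{-1}$ is the kernel $K$ of the evaluation map $L^{\oplus m}\to H^0(F\langle1\rangle)$. The image of this map is torsion-free, with slopes both $\geq0$ and $\leq0$. So $K$ is reflexive with $d(K)=0$. A suitable projection $K\to L^{\oplus r(K)}$ is injective, hence an isomorphism in codimension one, hence an isomorphism. Since $\Hom(L,K)=0$, we get $K=0$. This proves \eqref{eq:squeeze}.

By \eqref{eq:squeeze}, every $G\in\cP[0,1)$ fits in an exact sequence $0\to G'\to G\to G''\to0$ in $\cP[0,1)$ with $G'\in\rho\cH$ and $G''\in\rho\cH[-1]$. As $Z$ is a stability function on $\rho\cH$, it follows that $G''\in\cP(0)$, and that $\operatorname{Im}Z(G')>0$ unless $G'=0$. Thus $G=G'$ if $G\in\cP(0,1)$, and $G=G''$ if $G\in\cP(0)$. So $\cP(0,1]\subset\rho\cH$, and the two hearts coincide. Since $Z\circ\rho=\zeta Z$, the lemma follows.
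\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:order}]
By Lemma~\ref{lem:rotation} and Serre duality, $\gldim(\sigma)=\frac53$. The modules $I_p$ are lines. Up to a power of $\rho$, every moduli stack of semistable objects is a stack of Gieseker semistable $\cA$-modules. These are open and bounded, with projective good moduli spaces \cite[\S\S3--4]{Sim}. With Lemmas~\ref{lem:geometric} and~\ref{lem:lattice}, this shows that $\Ku(\cA)$ is a numerical cubic.

Let $e=3$, and consider $\xi=[I_{p'}]-[I_p]=[\cO_p]-[\cO_{p'}]\in K_0(\Ku(\cA))$. It is numerically trivial, so \eqref{eq:rho} gives $\rho^3\xi=\xi\langle3\rangle=\xi$. If $S^3\cong[5]$, then $\rho^3\cong[1]$ and $2\xi=0$. The homomorphism
\begin{equation}\label{eq:det}
\det(-\otimes^L_\cA\cA/J)\colon K_0(\cA)\to\operatorname{Pic}(\tC)
\end{equation}
sends $[\cO_p]$ to $\cO(p-\gamma p)$, where we choose $\gamma$ so that $\cO_p\otimes J=\cO_{\gamma p}$. Hence $2(1-\gamma)$ vanishes on the Jacobian of $\tC$. This is absurd, since $\tC$ has genus $7$ and $C$ has genus $3$.
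\end{proof}

\section{Exceptional orders from binary cubic forms}\label{sec:clifford}
Let $\eps=\zeta^2$ and $\delta=\eps^2-\eps$. Let $u,v,w$ be coordinates on $\PP^2$, and let $Q$ be a quadratic form in them. Let $R_0$ be the algebra over $\C[u,v,w]$ with generators $x,c,y$ and relations
\begin{equation}\label{eq:relations}
yx=\eps xy+c,\qquad cx=\eps^2xc+w,\qquad yc=\eps^2cy+u .
\end{equation}
It is graded, with $x,y$ in degree $1$, $c$ in degree $2$, and $u,v,w$ in degree $3$. Define
\begin{gather*}
R=R_0/(x^3-u,\,y^3-v),\qquad B=R/(c^3-Q),\\
f=Q^2+\delta u(3v-w)Q+vw^3+u^4-u^2w^2 .
\end{gather*}
Let $\cB_j$ be the sheaf on $\PP^2$ associated to $\bigoplus_mB_{j+3m}$. The goal of this section is the following.

\begin{prop}\label{prop:clifford}
For general $Q$, the sheaf $\cA=\cB_0$ is an exceptional order of type $(4,3)$, ramified along $C=\{f=0\}$. The Serre functor of $\Ku(\cA)$ satisfies $S^6\cong[10]$.
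\end{prop}

\begin{lemma}\label{lem:pbw}
$R$ is a noetherian domain of finite global dimension in which $c^3$ is central. The algebra $B$ is free over $\C[u,v,w]$ with basis $x^ic^jy^k$, where $0\leq i,j,k\leq2$.
\end{lemma}
\begin{proof}
Both reductions of $ycx$ by \eqref{eq:relations} give $\eps^2xcy+\eps^2c^2+wy+ux$. By the diamond lemma, the monomials $x^ic^jy^k$ form a basis of $R_0$. Eliminating $c$ turns the last two relations into
\[
w=x^2y+xyx+yx^2,\qquad u=xy^2+yxy+y^2x .
\]
Hence $[x^3,y]=[x,w]=0$, and likewise $[y^3,x]=0$. Since $1+\eps^2+\eps^4=0$, the last two relations in \eqref{eq:relations} also show that $c^3$ commutes with $x$ and $y$. So $x^3,y^3,c^3$ are central. This gives the basis of $B$, and shows that the $w^lx^ic^jy^k$ form a $\C$-basis of $R$.

Filter $R$ by giving $w,x$ weight $1$ and $c,y$ weight $2$. The associated graded ring is a skew polynomial ring in four variables, which gives the remaining claims.
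\end{proof}

Thus $R$ is the Clifford algebra of the binary cubic form with coefficients $(u,w,u,v)$.

\begin{lemma}\label{lem:casimir}
Put $h=(1-\eps)xc+\eps w$ and $\Omega=hy+c^2+\eps ux$. Then $\Omega$ is central, and in $B$ we have
\[
ch=\eps^2hc,\qquad hx=\eps^2xh,\qquad h^3=3\delta uQ+w^3,\qquad\Omega^3=f .
\]
\end{lemma}
\begin{proof}
The first two identities are immediate from \eqref{eq:relations}. So are
\[
[xcy,x]=\eps wxy+xc^2,\quad[c^2,x]=(\eps-1)xc^2-\eps wc,\quad[y,x]=(\eps-1)xy+c,
\]
which give $[\Omega,x]=0$. The anti-automorphism of $R_0$ exchanging $x$ with $y$ and $u$ with $w$ fixes $\Omega$, so also $[\Omega,y]=0$. In the division ring of fractions of $R$,
\[
x=\frac{hc^{-1}-\eps wc^{-1}}{1-\eps},\qquad
y=\Omega h^{-1}+\Big(\frac{\eps^2uw}{1-\eps}-c^3\Big)h^{-1}c^{-1}-\frac{\eps u}{1-\eps}\,c^{-1}.
\]
In each sum the terms $m_i$ satisfy $m_jm_i=\eta m_im_j$ for $i<j$, with $\eta$ a fixed primitive cube root of unity. So the cube of the sum is the sum of the cubes. Using $(1-\eps)^3=3\delta$, $x^3=u$ and $y^3=v$, we obtain
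\[
h^3=3\delta uc^3+w^3,\qquad\Omega^3=c^6+\delta u(3v-w)c^3+vw^3+u^4-u^2w^2.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:isorder}
For general $Q$, the curve $C$ is smooth and $\cA$ is an exceptional order of type $(4,3)$.
\end{lemma}
\begin{proof}
Put $Q'=Q+\frac\delta2u(3v-w)$. Then
\begin{equation}\label{eq:disc}
4f=4Q'^2-D,\qquad D=u^2w^2-4u^4-4vw^3-27u^2v^2+18u^2vw .
\end{equation}
Here $D$ is the discriminant of the binary cubic, a reduced quartic. A general $Q'$ avoids its singular points. By Bertini's theorem for the pencil spanned by $Q'^2$ and $D$, the curve $C$ is smooth for general $Q$. We also take $Q$ irreducible.

Counting degrees in Lemma~\ref{lem:pbw} gives
\[
\cA=\cO\oplus\cO(-1)^4\oplus\cO(-2)^4,\qquad\cB_2=\cO^4\oplus\cO(-1)^4\oplus\cO(-2).
\]
In particular $R\Gamma(\cA)=\C$. Since $u,v,w$ are cubic expressions in $x,y$, the $\cB_j$ are invertible bimodules with $\cB_i\otimes_\cA\cB_j=\cB_{i+j}$. So $J=\Omega\cB_{-4}$ is an invertible ideal with $J^3=\cA(-C)$. As vector bundles, $\deg\cA=-12$ and $\deg J=-24$.

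Generically, $\theta=\Omega/u$ is a central unit of degree $1$. The elements $h/\theta^3$ and $c/\theta^2$ generate a symbol algebra of degree $3$, which must be the generic fibre of $\cA$. So the form $\tr(ab)$ is generically non-degenerate, where $\tr$ is the trace of left multiplication. Sections of $J$ are nilpotent in the fibres over $C$, so $\tr(J)\subset\cO(-C)$. We obtain an injection of bimodules
\[
J^{-2}=J(C)\longrightarrow\cA^\vee .
\]
Both sides have rank $9$ and degree $12$, so it is an isomorphism. Away from $C$ the trace form is thus perfect, the fibres are semisimple, and $\cA$ is Azumaya.

The sheaf $\cA/J$ is killed by $f$ and has projective dimension $1$ over $\cO_{\PP^2}$. So it is a vector bundle on $C$, of rank $12/4=3$. By the isomorphism above, the $\cO_C$-dual of $\cA|_C$ is $J(C)/J$, and the annihilator of $J$ in it is $\cA/J$. Hence the trace form is perfect on $\cA/J$. Since $\tr$ vanishes on nilpotent elements, the fibres of $\cA/J$ are semisimple of dimension $3$. So $\cA/J=\cO_{\tC}$ for an \'etale triple cover $\tC\to C$.

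The element $h$ gives a section of the pullback of $\cO(1)$ to $\tC$. If $\tC$ were disconnected, it would have a component isomorphic to $C$, on which $h$ is a linear form $l$. Then $3\delta uQ=l^3-w^3$ on $C$, hence identically. This contradicts the irreducibility of $Q$.

Finally, $J$ is generated by $\Omega x^{-4}$ where $u\neq0$. Conjugation by this element multiplies $h$ by a primitive cube root of unity, so $\gamma$ has order $3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:clifford}]
It remains to show that $\rho^6\cong[2]$. The category $\mathrm{Coh}\,\cA$ is the category of finitely generated graded $B$-modules modulo those of finite length. Since $\omega_\cA=J\otimes\cO(1)\cong\cB_{-1}$, the functor $\langle1\rangle$ is the shift of grading $(1)$.

By the filtration in Lemma~\ref{lem:pbw}, $R$ is Artin--Schelter regular with Gorenstein parameter $1+1+2+3=7$. So $B$ is Gorenstein with parameter $1$. In this situation Orlov's theorem \cite[\S2]{Orl09} says that $N(F)=\bigoplus_{m\geq0}\RHom(L,F\langle m\rangle)$ induces an equivalence from $D^b(\cA)/\langle L\rangle\simeq\Ku(\cA)$ to the graded singularity category of $B$. For $F\in\Ku(\cA)$ the summand $m=0$ vanishes, so $N(\rho F)\cong N(F\langle1\rangle)=N(F)(1)$.

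As $c^3-Q$ is central of degree $6$, there is a functorial triangle $N(-6)[1]\to N\otimes^L_RB\to N$. Its middle term is perfect. Hence $(6)\cong[2]$ on the singularity category.
\end{proof}

\section{The surface of lines}\label{sec:lines}
Let $\cD$ be any numerical cubic, and let $M$ be the moduli space of lines of phase $0$. Lines have $\hom^1=2$ and $\hom^2=0$, so $M$ is a smooth proper surface, hence projective. It has a universal family $\cE$, because $\chi(1,1)=-1$. For families, $\RHom$ denotes the relative complex on the base. Define
\[
H=-c_1\RHom(\zeta^{-1},\cE),\qquad n=H^2 ,
\]
where $\zeta^{-1}$ stands for any object of that class. We compute in $H^*(M,\mathbb Q)$, and write $K$ for the canonical class.

\begin{prop}\label{prop:lines}
$M$ is a connected minimal surface of general type with $K=(n-2)H$, and $H$ has degree zero on every rational curve. Either $n=5$ and $(K^2,p_g,q)=(45,10,5)$, or $n=4$ and $(K^2,p_g,q)=(16,5,4)$.
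\end{prop}

Subscripts $1,2$ denote pullback from the factors of $M\times M$, and $\Delta$ is the diagonal. Let $\mathcal R=\RHom(\cE_1,\cE_2)[1]$.

\begin{lemma}\label{lem:ideal}
$M$ is connected, and $\mathcal R\cong I_\Delta\otimes\mathcal L$ for a line bundle $\mathcal L$. After twisting $\cE$ by a line bundle, $c_1(\mathcal L)=H_1+\Pi$ with $\Pi\in H^1\otimes H^1$ and $\Pi|_\Delta=-K-H$. Moreover,
\[
\alpha:=-\ch\RHom(1,\cE)=1-\pt,\qquad\beta:=-\ch\RHom(\zeta,\cE)=(1-\pt)e^{-H}.
\]
\end{lemma}
\begin{proof}
Away from $\Delta$, the complex $\mathcal R$ is a line bundle. Near $\Delta$ it is a complex $\cO\to\cO^2$ whose differential vanishes along $\Delta$. It vanishes transversally, because the Kodaira--Spencer map is bijective. So $\mathcal R\cong I_\Delta\otimes\mathcal L$.

On a fixed component of $M$, the complex $\RHom(E,\cE)[1]$ has $c_2=1$ if $E$ lies on that component, and $c_2=0$ otherwise. This number depends only on the class of $E$, so $M$ is connected.

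Twist $\cE$ so that $c_1(\mathcal L)=a_1+\Pi$ with $a\in H^2(M)$. Then $\alpha=1-\pt$. By \eqref{eq:serre}, $\RHom(\rho E,\cE)$ is dual to $\RHom(\cE,E)[2]$, so $\beta=(1-\pt)e^{-a}$. As $\zeta^{-1}=1-\zeta$, we get $a=H$. Restricting to $\Delta$ gives $T_M\cong\Omega_M\otimes\mathcal L|_\Delta$, so $c_1(\mathcal L)|_\Delta=-K$.
\end{proof}

\begin{lemma}\label{lem:kunneth}
The component of $\ch(\mathcal R)$ in $H^{ev}\otimes H^{ev}$ is $\alpha^\vee_1\alpha_2-\alpha^\vee_1\beta_2+\beta^\vee_1\beta_2$.
\end{lemma}
\begin{proof}
For $x\in\Z[\zeta]$ put $x^{(i)}=-\chi(\zeta^i,x)$. Formula \eqref{eq:euler} becomes
\[
-\chi(x,y)=x^{(0)}y^{(0)}-x^{(0)}y^{(1)}+x^{(1)}y^{(1)}.
\]
Let $\Phi\colon D^b(M)\to\cD\subset D^b(X)$ be the functor with kernel $\cE$, so that $\mathcal R$ is the kernel of $\Phi^R\Phi$ up to twist and shift. Apply the formula to classes in the image of $\Phi$. By Riemann--Roch and Serre duality on $M$, the two classes in the lemma have the same pairing with every exterior product of algebraic classes.

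It remains to see that $\Phi^R\Phi$ kills the transcendental part of $H^2(M)$. Its kernel is a rational Hodge substructure, so it suffices to kill $H^{2,0}(M)$. We use Hochschild homology, on which the action is compatible with the cohomological one \cite{MSt}. By \cite{CW}, the functor $\Phi^R$ sends a class $\eta\colon\mathrm{id}_X\to S_X[-2]$ to the composition
\[
\mathrm{id}_M\to\Phi^R\Phi\xrightarrow{\ \eta\ }\Phi^RS_X\Phi[-2]\to S_M[-2].
\]
For a line $E$ and $i\leq0$ we have $\Hom^i(E,S_XE[-2])=\Hom^{2-i}(E,E)^*=0$. Hence $\Hom(\cE,S_X\cE[-2])=0$, and the middle arrow is zero. So $\Phi^R\Phi$ vanishes on $\Hom(\mathrm{id}_M,S_M[-2])=H^{2,0}(M)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lines}]
Put $U=e^{-K-H}\mathrm{td}(M)^{-1}$, that is,
\[
U=1-(H+\tfrac12K)+\big(\tfrac12(H^2+KH)+\tfrac14K^2-\chi(\cO_M)\big)\pt .
\]
By Lemma~\ref{lem:ideal}, $e^{-H_1}\ch(\mathcal R)=e^\Pi-\Delta_*U$. So Lemma~\ref{lem:kunneth} reads
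\[
1+\frac{\Pi^2}2+\frac{\Pi^4}{24}-(\Delta_*U)^{ev}=(1-\pt_1)(1-\pt_2)-(1-e^{-H_1})(1-e^{-H_2}).
\]
The component in $H^2\otimes H^4$ gives $H+\frac12K=\frac n2H$. Thus $K=(n-2)H$ and $\Pi|_\Delta=-(n-1)H$. The components in $H^2\otimes H^2$ and $H^4\otimes H^4$ give
\begin{gather}
\tfrac12\Pi^2=\Delta^{2,2}-H_1H_2,\label{eq:22}\\
\tfrac1{24}\Pi^4=1-\tfrac14n^2+\tfrac12n(n-1)+\tfrac14n(n-2)^2-\chi(\cO_M),\label{eq:44}
\end{gather}
where $\Delta^{2,2}$ is the K\"unneth component of the diagonal.

Restricting \eqref{eq:22} to $\Delta$ gives $b_2=n+\frac12n(n-1)^2$, so $n\geq1$. Squaring it gives $\frac14\Pi^4=b_2-2n+n^2$. Substitute these in \eqref{eq:44}, and use Noether's formula $12\chi(\cO_M)=K^2+2-4q+b_2$. The result is
\[
12\chi(\cO_M)=2n^3-9n^2+7n+12,\qquad8q=-n^3+8n^2-3n-20 .
\]
Since $q\geq0$, we have $3\leq n\leq7$. Integrality of $\chi(\cO_M)$ excludes $n=3,7$, and integrality of $q$ excludes $n=6$. The values $n=4,5$ give the stated invariants.

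The class $\Pi|_\Delta$ is a sum of products of classes in $H^1$. So $H$ and $K$ have degree zero on rational curves, and $M$ is minimal. It is of general type since $p_g>0$ and $K^2>0$.
\end{proof}

\section{Reconstruction from a line}\label{sec:reconstruction}
We keep the notation of Section~\ref{sec:lines}, and put $e=2$ if $n=5$ and $e=3$ if $n=4$. In this section we prove the converse to Proposition~\ref{prop:order}.

\begin{prop}\label{prop:reconstruction}
There is an exceptional order $\cA$ of type $(n,e)$ with $\cD\simeq\Ku(\cA)$.
\end{prop}

We first find the curve $\tC$ inside $M$. We then glue an exceptional object to $\cD$, so that the points of $\tC$ become point-like objects. The plane arises by deforming sums of $e$ of them.

\subsection{The ramification curve}
For a family $\cF$ of lines of class $\zeta^k$, the class $H(\cF)=-c_1\RHom(\zeta^{k-1},\cF)$ is the pullback of $H$ along the classifying map. In particular, it is nef. Suppose that a family $\cF'$ of phase larger by $\frac13$ satisfies $\ch\RHom(\zeta x,\cF')=\ch\RHom(x,\cF)$ for all $x$. If $N$ is a line bundle and $\cF\otimes N\to\cF'$ vanishes nowhere, then the cone is a family of lines by Lemma~\ref{lem:cone}. From $1-\zeta=\zeta^{-1}$ and $\chi(\zeta,1)=-1$ we get
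\begin{equation}\label{eq:degree}
H\big(\Cone(\cF\otimes N\to\cF')\big)=H(\cF)-c_1(N).
\end{equation}

\begin{lemma}\label{lem:general}
\begin{enumerate}
\item Lines $E,F$ of phases $\varphi,\varphi+\frac13$ satisfy $\hom(E,F)\leq1$.
\item For general $E\in M$, there is no exact triangle $E\to F\to\rho F$ with $F$ a line of phase $\frac13$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1): A pencil of morphisms would give a family of cones over $\PP^1$ of $H$-degree $1$, by \eqref{eq:degree}. This contradicts Proposition~\ref{prop:lines}.

(2): In such a triangle $F$ determines $E$, by (1). So if the claim fails, then $\hom(F,\rho F)=1$ for all lines $F$, and the cones define a dominant morphism $g\colon M\to M$. In this case
\[
N=\Hom(\cE,\rho\cE),\qquad N'=\Hom^1(\cE,\rho\cE)^\vee=\Hom(\rho\cE,\rho^{-1}\cE[1])
\]
are line bundles, which we identify with their first Chern classes. As $M$ is minimal of general type, $g$ is an automorphism. So $g^*K=K$ and $g^*H=H$, and $N=0$ by \eqref{eq:degree}.

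Let $\mathcal G=\Cone(\cE\otimes N\to\rho\cE)$. The complexes $\RHom(\cE,\cE)$, $\RHom(\rho\cE,\cE)$ and $\RHom(\cE,\rho\cE)$ have first Chern classes $K$, $-K$ and $N'$. Hence
\[
K=g^*K=c_1\RHom(\mathcal G,\mathcal G)=3K-N' .
\]
Now apply \eqref{eq:degree} to $\rho\cE\otimes N'\to\rho^{-1}\cE[1]$. It shows that $H-2K=(5-2n)H$ is nef, which is false.
\end{proof}

Fix a general $E\in M$. For $p\in M$ put $F_p=\rho\cE_p$. The complex $\RHom(E,\rho\cE)$ has amplitude $[0,1]$ and rank zero. Let $\tC\subset M$ be the zero scheme of its determinant, so that $p\in\tC$ if and only if $\Hom(E,F_p)\neq0$. For $p\in\tC$, put $G_p=\Cone(E\to F_p)$, and define $\gamma p\in M$ by $F_{\gamma p}=\rho^{-1}G_p$.

\begin{lemma}\label{lem:curve}
$\tC$ is a smooth connected curve of class $H$, with $\deg T_{\tC}=-n(n-1)$. The map $\gamma$ is an automorphism of $\tC$ without fixed points.
\end{lemma}
\begin{proof}
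By Lemma~\ref{lem:general}(2), $\gamma p\neq p$. The differential of the equation of $\tC$ at $p$ is the map $\Hom^1(F_p,F_p)\to\Hom^1(E,F_p)=\C$. Its cokernel is $\Hom^2(G_p,F_p)=\Hom(F_p,F_{\gamma p})^*=0$. So $\tC$ is a smooth divisor. Its class $H$ is nef and big, so it is connected, and adjunction gives the degree.

We have $\hom^1(G_p,E)=1$ by Lemma~\ref{lem:general}(1). So $G_p$ determines $F_p$, and the morphism $\gamma$ is injective. As $\chi(G_p,E)=0$, also $\Hom(E,F_{\gamma p})^*=\Hom^2(G_p,E)\neq0$. Thus $\gamma p\in\tC$.
\end{proof}

Let $\cF$ be the family $\rho\cE|_{\tC}$, twisted so that it receives a nowhere vanishing morphism from $E\boxtimes\cO_{\tC}$. By the definition of $H$,
\begin{equation}\label{eq:minusn}
\deg\RHom(E,\cF)=-n .
\end{equation}

\subsection{Point objects}
Let $\tD$ be the gluing of $\cD$ and $D^b(\C)$ along $E$. It is geometric by \cite{Orl16}. Its objects are triples $P=(V,F,V\otimes E\to F)$ with $V\in D^b(\C)$ and $F\in\cD$. Writing $G=\Cone(V\otimes E\to F)$, there is a triangle
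\begin{equation}\label{eq:glue}
\RHom(G,F')\to\RHom(P,P')\to\RHom(V,V').
\end{equation}
The object $L=(\C,E,\mathrm{id})$ is exceptional, $\RHom(L,P)=V$, and $L^\perp=\cD$. Since $\cD$ is indecomposable and $E\neq0$, the category $\tD$ is connected.

Put $\tau=S_{\tD}[-2]$. By Serre duality and \eqref{eq:glue}, the components of $\tau P$ are
\begin{equation}\label{eq:tau}
V(\tau P)=\RHom(P,L)^*[-2],\qquad F(\tau P)=\rho^{-1}G .
\end{equation}
An object $F\in\cP(\frac13)$ has class $j\zeta$ with $j\geq0$, and we call $j$ its \emph{multiplicity}. For general $p\in\tC$ we have $\Hom(F_p,F)=0$ and $\Hom^2(G_p,F)=\Hom(F,F_{\gamma p})^*=0$. Hence
\begin{equation}\label{eq:bound}
\hom(E,F)\leq\hom^1(G_p,F)=j .
\end{equation}
By left exactness of $\Hom(E,-)$, the objects attaining equality are closed under subobjects and quotients. They form an abelian category $\cC$ of finite length, which we embed in $\tD$ by $F\mapsto(\Hom(E,F),F,\mathrm{ev})$. Its objects of multiplicity one are the \emph{points} $P_p=(\C,F_p)$ for $p\in\tC$. By \eqref{eq:glue}, objects of $\cC$ have $\Hom^i(P,P')=0$ for $i\notin\{0,1,2\}$, and $\chi(P,P')=0$.

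\begin{lemma}\label{lem:tau}
The functor $\tau$ maps $\cC$ to itself and preserves multiplicities, and $\tau P_p=P_{\gamma p}$.
\end{lemma}
\begin{proof}
Let $P\in\cC$ have multiplicity $j$, and suppose first that $G\in\cP(\frac23)$. Then $\RHom(G,E)$ lies in degrees $1,2$ and has Euler characteristic zero. The map $V^*\to\Hom^1(G,E)$ is injective as $\Hom(F,E)=0$. On the other hand, $\hom^2(G,E)=\hom(E,\rho^{-1}G)\leq j$ by \eqref{eq:bound}. So both dimensions equal $j$. By \eqref{eq:glue} and \eqref{eq:tau}, $\tau P$ is the object of $\cC$ attached to $\rho^{-1}G$. This applies in particular to the points.

It remains to prove that $G\in\cP(\frac23)$. As $G$ is exact in $P$, we may assume that $P$ is simple with $j\geq2$. For all $p\in\tC$, both $\Hom(P,P_p)$ and $\Hom^2(P,P_p)=\Hom(P_{\gamma^{-1}p},P)^*$ vanish. Hence $\RHom(P,P_p)=0$, and \eqref{eq:glue} gives
\[
\RHom(G,\cF)[1]\cong V^*\otimes\cO_{\tC}.
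\]
In particular $\deg\RHom(\zeta^2,\cF)=0$.

Take the triangle $G'\to G\to G''$ with $G'\in\cP[\frac23,1]$ and $G''\in\cP[\frac13,\frac23)$. We have $\Hom(G',F_p)=0$ and $\Hom^2(G'',F_p)=0$ by phases, and $\Hom(G'',F_p)\subset\Hom(G,F_p)=0$. So $\RHom(G'',\cF)[1]$ is a subbundle of a trivial bundle. If $G''\neq0$, its class is $a\zeta^2+b$ with $b>0$. By \eqref{eq:minusn} the subbundle then has degree $bn>0$, which is impossible. So $G=G'$, and since $[G]=j\zeta^2$, it is semistable.
\end{proof}

It follows that simple objects $P,P'\in\cC$ satisfy
\begin{equation}\label{eq:orth}
\RHom(P,P')=0\quad\text{unless }P'\cong P\text{ or }\Hom(P',\tau P)\neq0.
\end{equation}
For a point $P$, the nonzero groups to other points are $\Hom(P,P)$, $\Hom^1(P,P)$ and their Serre duals $\Hom^2(P,\tau P)$, $\Hom^1(P,\tau P)$. Each has dimension one.

Let $\mathbf P=(\cO_{\tC},\cF)$ be the family of points. There is a line bundle $\Lambda$ with $\tau\mathbf P\cong\gamma^*\mathbf P\otimes\Lambda$.

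\begin{lemma}\label{lem:ordergamma}
We have $\deg\Lambda=-n$, and $\gamma$ has order $e$.
\end{lemma}
\begin{proof}
Apply $\deg\RHom(\zeta,-)$ to the isomorphism $\rho^{-1}\Cone(E\boxtimes\cO\to\cF)\cong\gamma^*\cF\otimes\Lambda$. This gives
\[
\deg\RHom(\zeta^2,\cF)=\deg\RHom(\zeta,\cF)-\deg\Lambda .
\]
As $\zeta-\zeta^2=1$, the first claim follows from \eqref{eq:minusn}.

On $\tC\times\tC$, the complex $\RHom(\mathbf P_1,\mathbf P_2)$ is supported on the diagonal and the graph $\Gamma$ of $\gamma$. Near the diagonal it is a morphism of line bundles vanishing to first order, and near $\Gamma$ it is dual to such a complex. So its first Chern class is $\Gamma-\Delta_{\tC}$. By \eqref{eq:glue}, the restriction of $\Pi$ to $\tC\times\tC$ is therefore the $H^1\otimes H^1$ component of $\Delta_{\tC}-\Gamma$. Hence $1-\gamma^*$ has rank at most $2q(M)$ on $H^1(\tC)$, that is,
\[
g(\tC/\langle\gamma\rangle)\geq g(\tC)-q(M).
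\]
If $n=5$, then $g(\tC)=11$ and the quotient has genus at least $6$. By Riemann--Hurwitz, $\gamma$ has order $2$. If $n=4$, then $g(\tC)=7$ and the quotient has genus at least $3$, so the order is $2$ or $3$.

Suppose that $n=4$ and $\gamma^2=1$. Then $\Gamma$ is symmetric. The restriction $H^1(M)\to H^1(\tC)$ is injective as $H$ is nef and big, so $\Pi$ is invariant under exchanging the factors. Its component $\Pi'\in H^{1,0}\otimes H^{0,1}$ therefore satisfies $\Pi'|_\Delta=\frac12\Pi|_\Delta=-\frac32H$. Restrict the $H^{2,0}\otimes H^{0,2}$ component of \eqref{eq:22} to $\Delta$. This gives $p_g=\frac12(\frac32H)^2=\frac92$, a contradiction.
\end{proof}

As $e$ is prime, $\tC\to C:=\tC/\langle\gamma\rangle$ is an \'etale cover of degree $e$.

\subsection{The plane}
The objects of $\cC$ of multiplicity $e$ form an open substack $\mathfrak M$ of the stack of objects of $\tD$. Over the stack of semistable objects $F$ of class $e\zeta$, it is the relative Grassmannian of $e$-dimensional subspaces of $\Hom(E,F)$. By \eqref{eq:bound} it is a closed substack of that stack. So $\mathfrak M$ has a proper good moduli space $W$, on which $\tau$ acts.

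Let $\cX$ be the stack of objects $P\in\mathfrak M$ together with a one-dimensional space $\ell$ and an isomorphism $t\colon P\otimes\ell\to\tau P$, rigidified by the scalar automorphisms of $P$. If $P$ is simple, the corresponding point has no automorphisms. Otherwise $P$ has a point as a composition factor, since $e\leq3$. Its factors are then a $\gamma$-orbit, and its socle is $\tau$-invariant, so
\begin{equation}\label{eq:orbit}
P=P_p\oplus P_{\gamma p}\oplus\dots\oplus P_{\gamma^{e-1}p}.
\end{equation}
Here $t$ is unique up to isomorphism, and the automorphism group is $\mu_e$, acting on the summands by consecutive characters. So $\cX$ is a Deligne--Mumford stack, and $\cX\to W$ is a bijection onto the set of $\tau$-fixed points. Nonzero morphisms between pairs $(P,t)$ are isomorphisms, so $\cX$ is separated by the valuative criterion.

Choose an $e$-th root $\Lambda_0$ of $\bigotimes_{i=0}^{e-1}\gamma^{i*}\Lambda$; it has degree $-n$. The family $\bigoplus_{i=0}^{e-1}\tau^i\mathbf P\otimes\Lambda_0^{-i}$ defines an unramified map $\tC\to\cX$. Its image is a smooth closed curve $\Sigma\subset\cX$, a $\mu_e$-gerbe over $C$, consisting of the objects \eqref{eq:orbit}.

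\begin{lemma}\label{lem:smooth}
$\cX$ is smooth of dimension $2$ along $\Sigma$. The normal bundle $N$ of $\Sigma$ has degree $n^2$ on $\tC$, and $\mu_e$ acts faithfully on it.
\end{lemma}
\begin{proof}
Let $\vartheta(a)=t^{-1}\tau(a)t$, acting on $\RHom(P,P)$. The derived stack of objects has tangent complex $\RHom(P,P)[1]$ \cite{TV}, so the derived stack of pairs $(P,t)$ has tangent complex $\Cone(1-\vartheta)$. Rigidifying and rescaling $t$ remove the invariants and coinvariants of $\Hom(P,P)$. Hence $\cX$ has tangent space $\Hom^1(P,P)^\vartheta$, and an obstruction theory with
\[
0\to\Hom^1(P,P)_\vartheta\to\mathrm{Ob}\to\Hom^2(P,P)^\vartheta\to0 .
\]
Along $\Sigma$, the operator $\vartheta$ permutes the summands cyclically. On $\Hom^1(P_p,P_p)$, its $e$-th power is the differential of $\gamma^e=1$. The Serre pairing $\tr(tab)$ is $\vartheta$-invariant, so $\vartheta^e=1$ on the dual summands as well. On $\tC$, the tangent spaces therefore form the bundle $T_{\tC}\oplus N$, where
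\[
N=\Hom^1(\mathbf P,\tau\mathbf P\otimes\Lambda_0^{-1})=T_{\tC}^\vee\otimes\Lambda_0^{-1}.
\]
It has degree $n(n-1)+n=n^2$, and $\mu_e$ acts faithfully on it. The bundle $\mathrm{Ob}$ is filtered by $T_{\tC}$, $N$ and $\Lambda_0^{-1}$, all of degree at most $n^2$.

\'Etale locally, $\cX$ is defined by an ideal $\mathfrak a\subset(y^2)$ in a smooth surface containing $\Sigma=\{y=0\}$. Suppose $\mathfrak a\neq0$, and let $m\geq2$ be its order of vanishing along $\Sigma$. Taking leading terms gives a nonzero map $\mathfrak a/y\mathfrak a\to N^{-m}$, independent of the local embedding. The source is $H^{-1}$ of the cotangent complex of $\cX$ restricted to $\Sigma$, which is a quotient of $\mathrm{Ob}^\vee$. We obtain a nonzero map $N^m\to\mathrm{Ob}$. This is impossible, since $mn^2>n^2$.
\end{proof}

Let $\cX_0$ be the irreducible component of $\cX$ containing $\Sigma$, and let $W_0\subset W$ be the closure of its image. It is an irreducible proper surface of $\tau$-fixed points.

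\begin{lemma}\label{lem:proper}
$W_0$ is a smooth projective surface, and $\cX_0$ is its $e$-th root stack along $C$.
\end{lemma}
\begin{proof}
Let $P\in W_0$ be simple. Then $\hom^2(P,P)=\hom(P,\tau P)=1$, so $\hom^1(P,P)=2$. Hence near $P$ the space $W$ is smooth and equal to $W_0$. There $\tau$ is the identity, so $\cX\to W$ is an isomorphism near $P$.

Let $P=\bigoplus P_i$ be as in \eqref{eq:orbit}. By the slice theorem \cite{AHR}, the completed local ring of $W$ at $P$ is the ring of $(\C^*)^e$-invariants of the miniversal deformation ring. The latter has coordinates $z_i$ on $\Hom^1(P_i,P_i)$ and $a_i$ on $\Hom^1(P_i,P_{i+1})$, and one equation for each $\Hom^2(P_i,P_{i+1})$. By equivariance, the equations have the form
\[
a_i\,k_i(z_1,\dots,z_e,a)=0,\qquad a=a_1\cdots a_e .
\]
Their quadratic parts are given by the Yoneda product. So the part of $k_i$ linear in $z$ is $\lambda_iz_i+\lambda_i'z_{i+1}$, where $\lambda_i,\lambda_i'\neq0$ by Serre duality.

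Simple objects have $a\neq0$, and they are dense in $W_0$. So the germ of $W_0$ lies in $\{k_1=\dots=k_{e-1}=0\}$, which is a smooth surface germ in the coordinates $z_1,\dots,z_e,a$. The two germs are therefore equal.

Thus $W_0$ is smooth, hence projective. The coarse space of the smooth stack $\cX_0$ maps bijectively and birationally to it, and so isomorphically. The last claim follows from Lemma~\ref{lem:smooth}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reconstruction}]
The universal object on $\cX_0$ is twisted by a Brauer class, and its component $\mathbf V$ is a twisted vector bundle of rank $e$. Along $\Sigma$, the fibres of $\mathbf V$ contain each character of $\mu_e$ once. Let $\cA$ be the direct image of $\mathcal{E}nd(\mathbf V^\vee)$ on $W_0$. Then twisted sheaves on $\cX_0$ are the same as $\cA$-modules. The algebra $\cA$ is Azumaya away from $C$. \'Etale locally along $C$, it is the algebra of $e\times e$ matrices which are upper triangular modulo the equation of $C$. Its simple modules along $C$ are parametrized by $\tC$. So its radical $J$ along $C$ satisfies conditions (2) and (3) of Definition~\ref{def:order}.

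The universal object defines a functor $\Phi\colon D^b(W_0,\cA)\to\tD$. It sends the simple modules, which form a spanning class, to the points $P_p$ and the simple objects in $W_0$. We check that $\Phi$ is bijective on all $\Hom^i$ between simple modules. Over distinct points of $W_0$, both sides vanish by \eqref{eq:orth}. Over the same point, $\Phi$ is bijective on $\Hom^0$, and also on $\Hom^1$ by the descriptions of the tangent spaces above. The groups $\Hom^2$ have the same total dimension on both sides, and in $\tD$ they are spanned by products from $\Hom^1$, by Serre duality. So $\Phi$ is bijective on $\Hom^2$ as well.

By \cite[Theorem 2.3]{Bri99}, $\Phi$ is fully faithful. Since $\tau$ permutes the images of the simple modules, the left and right orthogonals of the image of $\Phi$ coincide. As $\tD$ is connected, $\Phi$ is an equivalence. Its left adjoint sends $L$ to $\mathbf V^\vee$, that is, to the module $\cA$. Hence $R\Gamma(\cA)=\C$ and $\cD\simeq\cA^\perp$.

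It remains to identify $W_0$. Tensoring with $\cA$ embeds $K_{num}(W_0)_{\mathbb Q}$ in $K_{num}(\tD)_{\mathbb Q}=\mathbb Q^3$, so $W_0$ has Picard rank one. The pullback of $\cO(C)$ to $\tC$ is $N^e$, so $C^2=n^2$. By adjunction,
\[
K_{W_0}\cdot C=\frac{n(n-1)}e-n^2<0 .
\]
So $W_0$ is a del Pezzo surface of Picard rank one. Thus $W_0=\PP^2$, and $C$ has degree $n$.
\end{proof}

\section{Classification of numerical cubics}\label{sec:main}
We now combine the preceding sections.

\begin{theorem}\label{thm:existence}
There exists a geometric non-commutative scheme $\cD$ with the following properties.
\begin{enumerate}
\item $\cD$ has no exceptional objects and no non-trivial semi-orthogonal decompositions.
\item $K_{num}(\cD)$ with its Euler form is isometric to $K_{num}(\Ku(Y))$.
\item $\inf_\sigma\gldim(\sigma)=\frac53$, attained by a Serre-invariant stability condition.
\item $S^6\cong[10]$, but $S^3\not\cong[5]$.
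\end{enumerate}
In particular, $\cD$ is neither the derived category of a variety nor the Kuznetsov component of a cubic threefold.
\end{theorem}
\begin{proof}
Take $\cD=\Ku(\cA)$ with $\cA$ as in Proposition~\ref{prop:clifford}, and apply Propositions~\ref{prop:order} and~\ref{prop:formal}. The last assertion follows from (4).
\end{proof}

To treat type $(5,2)$, we recall two facts about cubic threefolds.

First, projection from a general line makes the blow-up of a smooth cubic threefold $Y$ a conic bundle over $\PP^2$ with smooth quintic discriminant. Whenever the discriminant is smooth, the even Clifford algebra $\mathcal Cl_0=\cO\oplus\cO(-1)\oplus\cO(-2)^2$ is a maximal order of type $(5,2)$, and $\Ku(Y)\simeq\Ku(\mathcal Cl_0)$ by \cite[\S2]{BMMS}.

Second, let $\eta$ be a nonzero $2$-torsion line bundle on a smooth plane quintic $C$ with $h^0(\eta(1))=1$. Then the double cover defined by $\eta$ is the discriminant cover of such a conic bundle; see \cite[\S6]{Bea77} and \cite[Proposition 4.2]{Bea00}.

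\begin{lemma}\label{lem:quintic}
Every exceptional order $\cA$ of type $(5,2)$ is the even Clifford algebra of a smooth cubic threefold with a line.
\end{lemma}
\begin{proof}
Write $\cA/J=\cO_C\oplus\eta$. We have $H^2(\cA(1))=0$ and $\chi(\cA(1))=4$ by Lemma~\ref{lem:lattice}. Also $H^0(J(1))=H^0(\cA^\vee(-4))=H^2(\cA(1))^*=0$. As $h^0(\cO_C(1))=3$, it follows that $h^0(\eta(1))\geq1$.

A line bundle of degree $5$ with two sections on a smooth plane quintic has the form $\cO_C(1)(p-p')$. Since $C$ is not hyperelliptic, $\eta$ is not of the form $\cO(p-p')$. So $h^0(\eta(1))=1$, and $(C,\eta)$ comes from a cubic threefold.

The orders $\cA$ and $\mathcal Cl_0$ have the same ramification. Since $\mathrm{Br}(\PP^2)=0$, they lie in the same quaternion algebra \cite{AM}. The right $\cA$-module $L'=(\mathcal Cl_0\cdot\cA)^{\vee\vee}$ is locally projective with $r=1$. By maximality, $\mathcal{E}nd(L')=\mathcal Cl_0$, so $\chi(L',L')=1$. After twisting we may assume $d(L')=0$, and then \eqref{eq:RR} gives $\chi(L,L')=1$. As $\Hom^2(L,L')=0$, there is a nonzero map $L\to L'$. It is an isomorphism, because both modules are reflexive with $r=1$ and $d=0$. Hence $\cA\cong\mathcal Cl_0$.
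\end{proof}

\begin{theorem}\label{thm:classification}
A category $\cD$ is a numerical cubic if and only if one of the following holds.
\begin{enumerate}
\item $\cD\simeq\Ku(Y)$ for a smooth cubic threefold $Y$. In this case $S^3\cong[5]$, and $M$ has $(K^2,p_g,q)=(45,10,5)$.
\item $\cD\simeq\Ku(\cA)$ for an exceptional order of type $(4,3)$. In this case $S^3\not\cong[5]$, and $M$ has $(K^2,p_g,q)=(16,5,4)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Both kinds of categories are numerical cubics by Proposition~\ref{prop:order}. The statements on $S^3$ follow from \cite{Kuz} and Proposition~\ref{prop:order}, so the two cases exclude each other.

Conversely, let $\cD$ be a numerical cubic. By Proposition~\ref{prop:lines}, $n=H^2$ is $5$ or $4$, and it determines the invariants of $M$. By Proposition~\ref{prop:reconstruction} and Lemma~\ref{lem:quintic}, we are in case (1) if $n=5$, and in case (2) if $n=4$.
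\end{proof}

We end with the size of the second family. The Prym varieties of \'etale cyclic triple covers of curves of genus $3$ are abelian fourfolds of Weil type for $\mathbb Q(\sqrt{-3})$, and they form a four-dimensional family \cite{Sch88}.

\begin{corollary}\label{cor:moduli}
A general \'etale cyclic triple cover $\tC\to C$ of a plane quartic is the ramification of an exceptional order $\cA$ of type $(4,3)$. For any such order, the Albanese variety of the surface of lines of $\Ku(\cA)$ is isogenous to the Prym variety of the cover. In particular, the surfaces of lines of fake cubics have at least four moduli.
\end{corollary}
\begin{proof}
Consider the quartics $4Q'^2-\mathrm{disc}(l)$, where $l$ is a binary cubic whose coefficients are linear forms. The group $GL_2$ has an open orbit on hyperplanes in the space of binary cubics, and this orbit contains the hyperplane $(u,w,u,v)$. So a general quartic of this form is projectively equivalent to one in \eqref{eq:disc}.

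The differential of $(Q',l)\mapsto4Q'^2-\mathrm{disc}(l)$ has as image the degree $4$ part of $(Q')+I$, where $I$ is generated by the four partial derivatives of the discriminant at $l$. By $\mathfrak{sl}_2$-invariance, these are the maximal minors of a $3\times4$ matrix of linear forms, and they vanish only at the three points where $l$ is a cube. By the Hilbert--Burch theorem, $\C[u,v,w]/I$ is Cohen--Macaulay with Hilbert function $1,3,6,6,6,\dots$. So multiplication by a general $Q'$ is bijective from degree $2$ to degree $4$, and the differential is surjective. Thus a general quartic occurs. The moduli space of covers is irreducible, since $Sp_6(\mathbb F_3)$ is transitive on nonzero vectors. This proves the first claim.

The homomorphism \eqref{eq:det} induces a morphism $M\to\operatorname{Pic}(\tC)$, which sends $I_p$ to $\cO(\gamma p-p)$. So the image of $\operatorname{Alb}(M)$ contains the Prym variety. Both have dimension $4$, and the second claim follows.
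\end{proof}

\end{document}
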